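# Disordered topological edges are exactly one-way

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an interface between two gapped planar media whose Chern numbers differ by $\kappa\ne0$. The media may be gyromagnetic photonic crystals with discontinuous coefficients, or lattice Chern insulators. Topology fixes only the difference between the numbers of right-moving and left-moving channels. We prove that nondegenerate disorder along the edge, however weak or strong, removes everything else. Almost surely the spectrum in the bulk gap is purely absolutely continuous, with multiplicity exactly $|\kappa|$. Every wave in the gap travels ballistically in the direction $\operatorname{sgn}\kappa$, with the non-random velocity $\kappa/(2\pi n(E))$, where $n$ is the edge density of states. Along the way we prove that every ergodic edge has an asymptotic velocity operator, whose kernel is exactly the singular subspace.

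## 1. Introduction

Haldane and Raghu [HR] predicted, and Wang et al. [W] observed, that light can travel along the edge of a photonic crystal in one direction only, in spite of obstacles. Qiu and Zhang [QZ] studied a model of this experiment. For a clean interface they constructed two interface modes at one quasimomentum. They did not prove one-way propagation, and they left robustness against impurities open. We address these two questions.

### 1.1 Previous results

* **Signed counts.** The bulk-edge correspondence identifies $\kappa$ with the net edge current [KRS, EG, EGS]. For photonic interfaces that are periodic along the edge, signed mode counts are proved in [Dr, FS, LLZ]. A signed count allows counter-propagating waves and backscattering, and these do occur [Ba].
* **Weak disorder.** Mourre estimates give purely absolutely continuous (a.c.) edge spectrum for Landau Hamiltonians under restrictions on the disorder and the energy [DP, FGW].
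* **Arbitrary disorder.** Building on [ABJ], Bols–Werner [BW] and Drouot–Shapiro–Zhu [DSZ] proved that an a.c. component fills the gap. Becker–Yang [BY] proved that its multiplicity is at least $|\kappa|$, even in a mobility gap. They point out that this neither excludes singular spectrum nor determines the multiplicity.
* **Effective models.** Exact multiplicity and purity are known for one-dimensional random Dirac operators with finitely many channels, through transfer matrices [SS, LSS].
* **Ballistic motion.** Strong convergence of $X(t)/t$ to a nonzero limit is known for operators of special structure, such as periodic and certain almost periodic ones. See [GK] and the survey [DMY].

### 1.2 Setting

A *photonic medium* consists of an open set $O\subset\mathbb R^2$, a measurable Hermitian matrix field $A$ and a measurable function $\rho$, with $c\le A\le c^{-1}$ and $c\le\rho\le c^{-1}$. Define $T=-\nabla\cdot A\nabla$ by its form on $H^1_0(O)$, and put
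$$H=\rho^{-1/2}T\rho^{-1/2}\quad\text{on }L^2(O).$$
The two-dimensional Maxwell equation $\rho\,\partial_t^2u=\nabla\cdot A\nabla u$ has the positive-frequency solutions $\rho^{1/2}u=e^{-it\sqrt H}\psi$. Gyromagnetic materials have non-real $A$.

A *lattice medium* is a bounded self-adjoint operator $H$ of finite range on $\ell^2(O)$, where $O\subset\mathbb Z^2\times\{1,\dots,d\}$. In this case we put $\rho=1$. In both cases functions of $H$ are extended by zero outside $O$.

Let $\Lambda_m=1_{\{x_1\ge m\}}$, $\Lambda'_m=1_{\{x_2\ge m\}}$, $\Lambda=\Lambda_0$ and $\chi_m=\Lambda_m-\Lambda_{m+1}$. If $\Pi$ is the spectral projection below a gap of $H$, its Chern number [ASS, BES] is
$$\operatorname{Ch}(H)=2\pi i\operatorname{Tr}\Pi\big[[\Pi,\Lambda],[\Pi,\Lambda'_0]\big].$$
For a periodic medium this is the Chern number of the Bloch bundle, suitably oriented.

An **ergodic interface** is a measurable family $H=H_\omega$ of media of either kind, with uniform constants and fixed $O$, such that:

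1. $\omega$ lies in a standard probability space $\Omega$ with an invertible ergodic measure-preserving map $\theta$, and $H_{\theta\omega}$ is the unit translate of $H_\omega$ in $x_1$.
2. In $\{\pm x_2>r\}$ the medium coincides with a medium $H^\pm_\omega$, which is also covariant. A fixed open interval $\Delta$ misses the spectra of $H^\pm_\omega$. In the photonic case $\Delta\subset(0,\infty)$.

No smallness is assumed in the strip $|x_2|\le r$. A wall is the case in which $H^-$ has empty domain. Put
$$\kappa=\operatorname{Ch}(H^+)-\operatorname{Ch}(H^-).$$
This is almost surely constant (Lemma 6).

Fix an open interval $I$ with compact closure in $\Delta$. Let $P=1_I(H)$ and $\mathcal H=\operatorname{ran}P=\mathcal H_{\rm ac}\oplus\mathcal H_{\rm sing}$. Write $\mathcal H_{\rm ac}\cong\int_I^\oplus\mathfrak h_E\,dE$ for the spectral representation. The *edge density of states* is the finite measure
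$$S\mapsto\mathbb E\operatorname{Tr}\chi_01_S(H)\chi_0,\qquad S\subset I.$$
Let $n(E)$ be the density of its a.c. part.

Throughout, $f$ is smooth with $f'>0$ near $\bar I$. Maxwell dynamics corresponds to $f(E)=\sqrt E$, and Schrödinger dynamics to $f(E)=E$.

### 1.3 Results

**Theorem 1 (all ergodic interfaces).** There is a bounded covariant self-adjoint operator $V$ on $\mathcal H$, commuting with $H$, such that for each $f$ the following hold almost surely.

(a) For every $\psi\in\mathcal H$ and every bounded continuous $F$,
$$\big\|\big(F(x_1/t)-F(f'(H)V)\big)e^{-itf(H)}\psi\big\|\to0\qquad(t\to\pm\infty).\tag{1}$$

(b) $\ker V=\mathcal H_{\rm sing}$.

(c) For a.e. $E\in I$, $\dim\mathfrak h_E<\infty$ and the fibre $V(E)$ satisfies $\operatorname{tr}\operatorname{sgn}V(E)=\kappa$.

Both bulks may be empty. So Theorem 1 also shows that for every bounded ergodic Jacobi or strip operator, the a.c. states are exactly the ballistic ones.

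The main theorem assumes one of two kinds of disorder. In both, $\omega=(\omega',\xi)$. The parameter $\omega'$ describes an arbitrary ergodic background. The coordinates of $\xi$ are independent of each other and of $\omega'$. Each has a Lebesgue density, and their laws are invariant under translation in $x_1$.

**(D1) Random permittivity.** There is a disc $B\subset O\cap\{0<x_1<1\}$ such that $A=A_{\omega'}$ and
$$\rho_\omega(x)=\rho^0_{\omega'}(x)+\sum_{m\in\mathbb Z}\sum_{j\ge0}\xi_{m,j}\,w_j(x-me_1).$$
Here $w_0=1_B,w_1,w_2,\dots$ are the monomials restricted to $B$. We require $|\xi_{m,j}|\le a_j$ with $\sum_j a_j\|w_j\|_\infty<\inf\rho^0$. The matrix $A$ is Lipschitz on $B$. Finally, unique continuation holds: an $H^1_{\rm loc}(O)$ solution of $-\nabla\cdot A\nabla u=E\rho u$ that vanishes on $B$ vanishes identically.

**(D2) Anderson disorder.** $H_\omega=H^0_{\omega'}+\sum_{x\in O}\xi_x|\delta_x\rangle\langle\delta_x|$ is a lattice medium whose hopping graph is connected. The law of $\xi_x$ may depend on $x_2$. For example, the disorder may be strong near the edge and weak in the bulk.

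In (D1) the disc and the amplitudes may be arbitrarily small. Unique continuation holds if $O$ is connected and $A$ is piecewise Lipschitz across a locally finite family of smooth arcs meeting only at endpoints. Indeed, on each piece the imaginary part of $A$ contributes a bounded first-order term, so [Hö, §17.2] applies. A solution that vanishes on one side of an arc also solves the equation with the coefficients extended from the other side.

**Theorem 2 (main theorem).** Let an ergodic interface satisfy (D1) or (D2), and let $\kappa\ne0$. Then almost surely:

(a) The spectrum of $H$ in $I$ is purely absolutely continuous, with multiplicity exactly $|\kappa|$.

(b) We have $0<n(E)<\infty$ for a.e. $E\in I$, and
$$V=v(H),\qquad v(E)=\frac{\kappa}{2\pi\,n(E)}.\tag{2}$$

If instead $\kappa=0$, then almost surely the spectrum in $I$ is purely singular and $V=0$.

For $\kappa>0$ it follows that
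$$\|1_{\{x_1<a\}}e^{-itf(H)}\psi\|\to0\qquad(t\to+\infty)$$
for *every* $\psi\in\mathcal H$ and every $a$. Nothing is trapped and nothing is sent back. When $|\kappa|>1$, all channels have the same speed.

**Corollary 3 (obstacles).** Let $\kappa\neq0$ in Theorem 2. Almost surely the following holds for every medium $H'$ that differs from $H$ only in a bounded set. Every a.c. state of $H'$ with spectrum in $I$ satisfies (1), with $H'$ and $v(H')$ in place of $H$ and $V$. Thus every bounded obstacle, including a metal one, transmits perfectly.

The next statement places the crystal of [QZ] in this setting.

**Proposition 4.** Let $A_\delta=a\,\mathrm{Id}+\delta b\,\sigma_2$, where $\sigma_j$ are the Pauli matrices. Let $a,b,\rho$ be real, bounded, $\mathbb Z^2$-periodic and invariant under the quarter turn. Assume that at $\delta=0$:

1. Two consecutive bands satisfy $\lambda_p<\lambda_*<\lambda_{p+1}$ except at $(\pi,\pi)$, where both equal $\lambda_*$ and this eigenvalue has multiplicity two.
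2. The half turn acts as $-1$ on this eigenspace.
3. The form $\int b\,\sigma_2\nabla u\cdot\overline{\nabla u'}$ does not vanish identically on it.

Then for small $\delta\ne0$, $\lambda_*$ lies in a full gap, whose Chern number $C(\delta)=-C(-\delta)$ is odd. If the two bands separate quadratically in every direction, then $|C(\delta)|=1$.

These three hypotheses follow from those of [QZ]. So Theorem 2 applies to their interface, with $\kappa=\pm2C(\delta)\neq0$, once the disorder (D1) is added. It also applies with $\kappa=C(\delta)$ to a metal wall, which is the geometry of [W].

**Scope.** We need a spectral gap in the bulk, not just a mobility gap. We obtain no rate in (1), and we do not claim localization when $\kappa=0$. Proposition 4 keeps the band hypotheses of [QZ].

**Method.** A noncommutative ergodic theorem produces $V$, and gives the *same* limit as $t\to+\infty$ and $t\to-\infty$. Resampling the disorder in one cell gives another typical medium. Hence scattering by that local change must conserve $V$. Unique continuation shows that local changes couple any two channels, so $V(E)$ is a scalar. A related argument shows that trapped states couple to the open channels. No transfer matrices are used. The first step is a dynamical counterpart of the reflectionless property in Kotani theory [Ko, BRS].

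## 2. Locality and the edge current

Let $q_a$ be the indicator of the cell $a+[0,1)^2$, $a\in\mathbb Z^2$. Call an operator $Y$ *local near* $Z\subset\mathbb R^2$ if
$$\|q_aYq_b\|_1\le C_N\langle a-b\rangle^{-N}\langle\operatorname{dist}(a,Z)\rangle^{-N}\quad\text{for all }N.$$
Call it *local* if this holds with $Z=\mathbb R^2$. Summing over cells gives three facts:

* Multiplication by a local operator preserves locality near $Z$.
* If $Y$ is local, then $[Y,\Lambda_m]$ is local near $\{x_1=m\}$, and similarly for $\Lambda'_m$.
* An operator that is local near a vertical line and near a horizontal strip is trace class.

**Lemma 5.** Let $F\in C_c^\infty(\mathbb R)$. Then $F(H)$ is local. For two media, $F(H)-F(H')$ is local near the set where they differ. The constants are uniform in the media.

*Proof.* On the lattice, approximate $F$ by polynomials of degree $m$ with error $O(m^{-N})$.

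In the continuum, $F(H)=\int\phi(t)\cos(t\sqrt H)\,dt$ for a Schwartz function $\phi$. The wave equation has finite propagation speed. By uniqueness, waves in two media agree until they reach the set where the media differ. This gives both estimates in operator norm.

For a cutoff $\eta$ around a cell, Caccioppoli's inequality gives
$$\|\eta u\|_{H^1}\le C\big(\|u\|_{L^2(\operatorname{supp}\eta)}+\|Tu\|_{L^2(\operatorname{supp}\eta)}\big).\tag{3}$$
The embedding $H_0^1\to L^2$ on a square lies in the Schatten class $\mathfrak S_4$. Applying (3) to $u=\rho^{-1/2}F(H)q_bg$ upgrades the first estimate to the $\mathfrak S_4$ norm.

Now write $F=F\tilde F^4$, where $\tilde F\in C_c^\infty$ equals $1$ on $\operatorname{supp}F$. Insert $\sum_c q_c$ between the factors and use Hölder's inequality. For the difference, telescope the product. Each term has one difference and four factors with $\mathfrak S_4$ bounds. ∎

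Take $\varphi\in C_c^\infty(\Delta)$ equal to $1$ on $I$. Since $\varphi(H^\pm)=0$, the operator $\varphi(H)$ is local near the strip $|x_2|\le r$. Hence $\chi_mP$ is trace class, with uniformly bounded trace norm. So is the current operator
$$J=i[HP,P\Lambda P]=P\varphi(H)\,i[H\varphi(H),\Lambda]P.$$
For smooth $k$, and bounded $Y$ on $\mathcal H$ commuting with $H$,
$$\operatorname{Tr}\big(Y\,i[k(H),P\Lambda P]\big)=\operatorname{Tr}\big(Yk'(H)J\big).\tag{4}$$
For $k(E)=e^{isE}$ this follows from Duhamel's formula and cyclicity. The general case follows by Fourier superposition.

The next lemma is the bulk-edge correspondence [KRS, EG, EGS]. We include a proof that covers rough coefficients.

**Lemma 6.** For Borel $S\subset I$, $\operatorname{Tr}(1_S(H)J)=\kappa|S|/2\pi$. The number $\kappa$ is almost surely constant.

*Proof.* For local $G$ put $D=[G,\Lambda]$ and $c_m(G)=\operatorname{Tr}G[D,[G,\Lambda'_m]]$. For $l<m$ let $\eta=\Lambda'_l-\Lambda'_m$. By cyclicity,
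$$c_l(G)-c_m(G)=\operatorname{Tr}\big([[G,D],G]\eta\big).$$
We have $[[G,D],G]=3GDG-[G^3,\Lambda]$. The operator $[G^3,\Lambda]\eta$ is trace class and its diagonal blocks vanish. Therefore
$$c_l(G)-c_m(G)=3\operatorname{Tr}(GDG\eta).\tag{5}$$
If $G$ is a projection, then $GDG=0$ and $c_m(G)$ does not depend on $m$.

Let $g$ be smooth, equal to $1$ to the left and to $0$ to the right of a compact subinterval of $I$. Put $G=g(H)$. The operators $\Pi_\pm=g(H^\pm)$ are the bulk projections. By Lemma 5, $G-\Pi_\pm$ is local near $\{\pm x_2\le r\}$. It follows that $c_m(G)\to c_0(\Pi_\pm)$ as $m\to\pm\infty$. Since $\Pi_\pm[\Pi_\pm,\Lambda]\Pi_\pm=0$, it also follows that $GDG$ is trace class. Thus (5) gives
$$\kappa/2\pi i=-3\operatorname{Tr}GDG.$$

On the spectral subspaces below and above $I$, $G$ is a scalar, so the compression of $GDG$ vanishes. Put $\nu(S)=\operatorname{Tr}(1_S(H)J)$. By (4), $\operatorname{Tr}GDG=-i\int g^2g'\,d\nu$. Hence
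$$\int(g^3)'\,d\nu=-\kappa/2\pi.$$
Given real $\phi\in C_c^\infty(I)$, choose $g$ positive on $\operatorname{supp}\phi$ and replace $g^3$ by $g^3+\varepsilon\phi$. This shows $\int\phi'd\nu=0$. So $\nu$ is a multiple of Lebesgue measure, and the multiple is $\kappa/2\pi$.

Translating $\Lambda$ changes $J$ by the commutator of $HP$ with a trace class operator, which does not change $\nu$. So $\kappa$ is $\theta$-invariant. ∎

## 3. Proof of Theorem 1

Write $g\mapsto\hat g$ for the spectral representation of $\mathcal H_{\rm ac}$. A Hilbert–Schmidt operator $L$ from $\mathcal H$ to a Hilbert space has an a.e. unique Hilbert–Schmidt kernel $L(E)$ on $\mathfrak h_E$. It satisfies $Lg=\int L(E)\hat g(E)\,dE$ for $g\in\mathcal H_{\rm ac}$. The function $\|L(E)\|_2^2$ is the a.c. density of the measure $S\mapsto\operatorname{Tr}L1_S(H)L^*$. By Plancherel's theorem,
$$\int_{\mathbb R}\|Le^{-itH}g\|^2dt=2\pi\int_I\|L(E)\hat g(E)\|^2dE.\tag{6}$$

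Let $\mathcal M$ be the von Neumann algebra of essentially bounded, measurable, covariant families of operators. It carries the faithful normal trace $\tau(Y)=\mathbb E\operatorname{Tr}\chi_0Y\chi_0$; see [BES, LPV]. Since $\tau(P)<\infty$, this trace is finite on $P\mathcal MP$.

We use **Lance's ergodic theorem** [La]. Let $\alpha$ be an automorphism of a von Neumann algebra that preserves a finite faithful normal trace $\tau$, and let $y$ be an element of the algebra. Then there is an element $\bar y$ such that, for every $\varepsilon>0$, some projection $p$ satisfies $\tau(1-p)<\varepsilon$ and
$$\Big\|\Big(\frac1m\sum_{j=0}^{m-1}\alpha^j(y)-\bar y\Big)p\Big\|\to0.$$

### Part (a)

Choose a smooth nondecreasing $k$ that vanishes for large $E$ and equals $f+\text{const}$ near $\bar I$. Put $K=k(H)$ and $X=\lfloor x_1\rfloor$. By Lemma 5, $U=i[K,X]$ is bounded, and it belongs to $\mathcal M$. On the domain of $X$,
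$$e^{itK}Xe^{-itK}=X+tU_t,\qquad U_t=\frac1t\int_0^te^{isK}Ue^{-isK}ds.\tag{7}$$

Apply Lance's theorem in $P\mathcal MP$ to $y=PU_1P$ and $\alpha=\operatorname{Ad}e^{\pm iK}$. Take projections $p_l$ with $\tau(P-p_l)\to0$. Their supremum is $P$, so for a.e. $\omega$ their ranges span a dense subspace of $\mathcal H$. The $U_t$ are uniformly bounded. Hence almost surely $PU_tP$ converges strongly as $t\to+\infty$ and as $t\to-\infty$.

By von Neumann's mean ergodic theorem in $L^2(P\mathcal MP,\tau)$, both limits equal the orthogonal projection of $PUP$ onto the elements that commute with $K$. Call this common limit $V_f$. Since $k$ is injective on $I$, commuting with $K$ on $\mathcal H$ is the same as commuting with $H$.

Let $S\subset I$ be compact. The spectra of $K$ on $\operatorname{ran}1_S(H)$ and on $\mathcal H^\perp$ are disjoint. So the Sylvester equation $i[K,Y]=(1-P)U1_S(H)$ has a bounded solution $Y$, and $\|(1-P)U_t1_S(H)\|=O(1/|t|)$. By density, $U_t\psi\to V_f\psi$ for all $\psi\in\mathcal H$.

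Put $Q_t=e^{itK}(x_1/t)e^{-itK}$. Let $z\notin\mathbb R$, $\psi\in\mathcal H$ and $\phi=(V_f-z)^{-1}\psi$. For $\phi'$ in the domain of $X$, (7) gives $Q_t\phi'=U_t\phi'+O(1/|t|)$. Therefore
$$\limsup\|(Q_t-z)^{-1}\psi-\phi'\|\le|\operatorname{Im}z|^{-1}\limsup\|\psi-(Q_t-z)\phi'\|\le C_z\|\phi-\phi'\|.$$
Letting $\phi'\to\phi$ gives $(Q_t-z)^{-1}\psi\to(V_f-z)^{-1}\psi$. Resolvents span a dense subspace of $C_0(\mathbb R)$, so $F(Q_t)\psi\to F(V_f)\psi$ for $F\in C_0(\mathbb R)$. Inserting a cutoff equal to $1$ on $\sigma(V_f)$ extends this to bounded continuous $F$.

It remains to identify $V_f$. Let $Y\in P\mathcal MP$ commute with $H$. We have $U\chi_0=\sum_mi[K,\Lambda_m]\chi_0$, and $\sum_m\|P[K,\Lambda_m]\chi_0\|_1$ is uniformly bounded. By covariance and (4),
$$\tau(YV_f)=\tau(YU)=\sum_m\mathbb E\operatorname{Tr}\big(\chi_{-m}Y\,i[K,\Lambda]\chi_{-m}\big)=\mathbb E\operatorname{Tr}\big(Yf'(H)J\big).\tag{8}$$
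Let $V$ be $V_f$ for $f(E)=E$. Then (8) gives $\tau(Y(V_f-f'(H)V))=0$ for all such $Y$. Hence $V_f=f'(H)V$, which proves (a).

Together with Lemma 6, (8) also gives
$$\tau(1_S(H)V)=\kappa|S|/2\pi.\tag{9}$$

### Part (b)

*$V$ is injective on $\mathcal H_{\rm ac}$.* This is a version of Guarneri's argument [Gu]. Let $d_m(\omega,E)$ be the a.c. density of $S\mapsto\operatorname{Tr}\chi_m1_S(H)\chi_m$. It is stationary in $m$, and $\mathbb E\int_I d_0\,dE<\infty$. By the theorems of Birkhoff and Fubini,
$$d^*(\omega,E):=\sup_{\ell\ge1}\ \ell^{-1}\sum_{|m|\le\ell}d_m(\omega,E)<\infty\quad\text{for a.e. }(\omega,E).$$

Suppose $0\neq g\in\mathcal H_{\rm ac}\cap\ker V$. After applying a spectral projection of $H$, we may assume $d^*\le C$ wherever $\hat g\ne0$. Fix $\varepsilon>0$. For large $s$, (6) gives
$$\int_{s/2}^{s}\|1_{\{|X|\le\varepsilon s\}}e^{-itH}g\|^2dt\le2\pi C\varepsilon s\|g\|^2.$$
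By (a) and $Vg=0$, the integrand tends to $\|g\|^2$ uniformly on $[s/2,s]$ as $s\to\infty$. This is impossible for small $\varepsilon$.

*$V$ vanishes on $\mathcal H_{\rm sing}$.* The projection $P_{\rm sing}$ belongs to $\mathcal M$ and commutes with $V$. Let $H_0$ be the restriction of $H$ to $\mathcal H_{\rm sing}$, and put $Y=VP_{\rm sing}\Lambda P_{\rm sing}$. By (8),
$$\tau(V^2P_{\rm sing})=\mathbb E\operatorname{Tr}\,i[H_0,Y],$$
and this commutator is trace class. We show that its trace is zero by a standard device (cf. [Vo]).

Take $g_1,\dots,g_m\in\mathcal H_{\rm sing}$ and $\varepsilon>0$. There are finitely many disjoint intervals $S_l$, of total length less than $\varepsilon/m$, which carry all but $\varepsilon$ of the spectral measure of each $g_j$. Let $p$ project onto the span of the vectors $1_{S_l}(H)g_j$. Then
$$\|(1-p)g_j\|^2\le\varepsilon,\qquad\|[p,H_0]\|_1\le2m\sum_l|S_l|\le2\varepsilon.$$
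So there are finite-rank projections $p\to1$ strongly with $\|[p,H_0]\|_1\to0$. Hence
$$\operatorname{Tr}[H_0,Y]=\lim\operatorname{Tr}\big(p[H_0,Y]\big)=\lim\operatorname{Tr}\big([p,H_0]Y\big)=0.$$
Since $\tau$ is faithful, $VP_{\rm sing}=0$.

### Part (c)

Let $g\in\mathcal H_{\rm ac}$ have bounded $\hat g$, and put $g_t=e^{-itH}g$. By (a) and (b),
$$\langle g_t,\Lambda g_t\rangle\to\langle g,1_{\{\pm V>0\}}g\rangle\qquad(t\to\pm\infty).$$
These limits are the asymptotic projections of Davies and Simon [DS]. The time derivative of the left side is $\langle g_t,Jg_t\rangle$.

Factor $J=L_1^*L_2$ with $L_1,L_2$ Hilbert–Schmidt. The polarized form of (6) gives
$$\langle g,(\operatorname{sgn}V)g\rangle=\int_{\mathbb R}\langle g_t,Jg_t\rangle\,dt=2\pi\int_I\langle L_1(E)\hat g(E),L_2(E)\hat g(E)\rangle\,dE.$$
So $\operatorname{sgn}V(E)=2\pi L_1(E)^*L_2(E)$ for a.e. $E$. This operator is both unitary and trace class, so $\dim\mathfrak h_E<\infty$. Its trace is $2\pi$ times the a.c. density of $S\mapsto\operatorname{Tr}(1_S(H)J)$. By Lemma 6 that trace equals $\kappa$. ∎

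## 4. Local changes of the medium

This section is deterministic.

**Lemma 7.** Suppose $H$ and $H'$ differ only in a bounded set. Then there are unitaries $W_\pm:\mathcal H_{\rm ac}\to\mathcal H'_{\rm ac}$ with $H'W_\pm=W_\pm H$ and
$$\|e^{-itf(H)}g-e^{-itf(H')}W_\pm g\|\to0\qquad(t\to\pm\infty).$$

*Proof.* Take $k$ as in Section 3. By Lemma 5, $k(H)-k(H')$ is trace class. By the Kato–Rosenblum theorem [Ya, Ch. 6], the wave operators of this pair exist and are complete. Restrict them to the spectral subspaces for $k(I)$, noting that $k^{-1}(k(I))=I$ and that $k$ is a diffeomorphism on $I$. ∎

Corollary 3 follows at once from Theorem 2 and Lemma 7. From now on $f(E)=E$.

Let $B$ be the disc in (D1), or a finite set of lattice sites. Let $w$ be a bounded real function on $B$. We treat the two cases together:

* In the photonic case, $H^w$ is the medium with $\rho^w=\rho+w$, assumed bounded below by a positive constant. Put $e(z)=z$.
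* On the lattice, $H^w=H-w$. Put $e(z)=1$.

A superscript $w$ marks objects belonging to $H^w$. Define
$$L_Bg=(\rho^{-1/2}g)|_B,\qquad M(z)=L_B(H-z)^{-1}L_B^*.$$
In the photonic case $\rho^{-1/2}(H-z)^{-1}\rho^{-1/2}=(T-z\rho)^{-1}$. So in both cases the resolvent identity gives
$$(\rho/\rho^w)^{1/2}(H^w-z)^{-1}(L_B^w)^*=(H-z)^{-1}L_B^*(1+ewM^w),\tag{10}$$
$$M^w=M(1-ewM)^{-1}.\tag{11}$$

The operator $M(z)$ is compact, and $L_B1_S(H)$ is Hilbert–Schmidt for bounded $S$. A resolvent sandwiched between Hilbert–Schmidt operators has boundary values in Hilbert–Schmidt norm almost everywhere [Ya, §6.1]. Hence $M_\pm(E)=M(E\pm i0)$ exist in operator norm for a.e. real $E$, and $M_-=M_+^*$.

Let $\Gamma(E):L^2(B)\to\mathfrak h_E$ be the adjoint of the kernel of $L_BP$. Then
$$M_+-M_-=2\pi i\,\Gamma^*\Gamma\quad\text{a.e. in }I.\tag{12}$$

**Lemma 8.** For $u\in L^2(B)$ let $h=(L_B^w)^*u$. Then, for a.e. $E\in I$,
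$$(W_\pm^*P^w_{\rm ac}h)^\wedge(E)=\Gamma(E)\big(1+e(E)wM^w_\pm(E)\big)u.$$

*Proof.* Let $g\in\mathcal H_{\rm ac}$ and $z=E\pm i\varepsilon$. Since $1_Be^{-itH}g\to0$,
$$\langle W_\pm g,h\rangle=\lim_{t\to\pm\infty}\langle e^{-itH}g,(\rho/\rho^w)^{1/2}e^{-itH^w}h\rangle.$$
Taking Abel means and using Plancherel's theorem, this equals
$$\lim_{\varepsilon\downarrow0}\int_{\mathbb R}\frac\varepsilon\pi\big\langle(H-z)^{-1}g,(\rho/\rho^w)^{1/2}(H^w-z)^{-1}h\big\rangle\,dE.$$
By (10) the integrand is $\langle\phi_\varepsilon(E),(1+e(z)wM^w(z))u\rangle$. Here $\phi_\varepsilon$ is the Poisson integral of the integrable function $\Gamma^*\hat g$. So the integrand converges a.e. to $\langle\hat g,\Gamma(1+ewM^w_\pm)u\rangle$.

The integrand is bounded by $C(a_\varepsilon b_\varepsilon)^{1/2}$, where $a_\varepsilon$ and $b_\varepsilon$ are the Poisson integrals of the spectral measures of $g$ and $h$. The function $a_\varepsilon$ converges in $L^1$, because $g$ is a.c., and $b_\varepsilon$ is bounded in $L^1$. Vitali's theorem allows us to pass to the limit. ∎

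Call a medium *good* if (1) holds for $f(E)=E$, in both time directions, with one bounded self-adjoint $V$ commuting with $H$.

**Lemma 9.** If $H$ and $H^w$ are good, then $V^wW_\pm=W_\pm V$. If $H$ and $H^{t_lw}$ are good for some sequence $0\ne t_l\to0$, then
$$\Gamma^*\big[V(E),\Gamma w\Gamma^*\big]\Gamma=0\quad\text{for a.e. }E\in I.\tag{13}$$

*Proof.* Choose a bounded continuous $F$ with $F(s)=s$ on the spectra of $V$ and $V^w$. Lemma 7 and (1) give $\langle W_\pm g,V^wW_\pm g\rangle=\langle g,Vg\rangle$. This proves the first claim.

In particular $W_+VW_+^*=W_-VW_-^*$. Put $D=\Gamma^*V(E)\Gamma$. Compute the density of $S\mapsto\langle h,V^wP_{\rm ac}^w1_S(H^w)h\rangle$ by Lemma 8, once with each sign. This gives, a.e.,
$$(1+eM^w_-w)D(1+ewM^w_+)=(1+eM^w_+w)D(1+ewM^w_-).$$
Replace $w$ by $t_lw$, subtract $D$, divide by $et_l$ and let $l\to\infty$. By (11), $M_\pm^{t_lw}\to M_\pm$. We obtain
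$$Dw(M_+-M_-)=(M_+-M_-)wD.$$
By (12) this is (13). ∎

The next lemma is a form of the Simon–Wolff spectral averaging argument [SW].

**Lemma 10.** Suppose that $M_+(E)$ has no nonzero real eigenvalue, for a.e. $E\in I$. Then $L_B^wP^w_{\rm sing}=0$ for $w=s1_B$ and a.e. real $s$ for which $H^w$ is defined.

*Proof.* Fix $u\in L^2(B)$. Let $\mu_s$ be the spectral measure whose Borel transform is $\langle u,M^{s1_B}(z)u\rangle$. By the Fredholm alternative and (11), this transform has finite boundary values on $I\setminus N$, where $N$ is a null set independent of $s$. So the singular part of $\mu_s|_I$ is carried by $N$. It suffices to show that $\mu_s(N)=0$ for a.e. $s$, and then to let $u$ run through a basis.

Fix $z$ with $\operatorname{Im}z>0$ and put $\Phi=e(z)M(z)$. Then $\operatorname{Im}\Phi\ge0$, because
$$\operatorname{Im}\frac{e(z)}{\lambda-z}=\frac{e(\lambda)\operatorname{Im}z}{|\lambda-z|^2}\ge0\quad\text{for }\lambda\in\sigma(H).$$
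If $\operatorname{Im}s>0$ and $y=\Phi(u+sy)$, then $\operatorname{Im}\langle u,y\rangle\ge\operatorname{Im}s\,\|y\|^2$. It follows that $1-s\Phi$ is invertible. It also follows that $s\mapsto\langle u,\Phi(1-s\Phi)^{-1}u\rangle$ is a Herglotz function bounded by $\|u\|^2/\operatorname{Im}s$. It is therefore the Borel transform of a measure of mass at most $\|u\|^2$. By (11) and Fatou's lemma,
$$\int ds\int\frac{e(\lambda)\operatorname{Im}z}{|\lambda-z|^2}\,d\mu_s(\lambda)\le\pi\|u\|^2.$$
This holds for all $z$, so the measure $\int\mu_s\,ds$ has bounded density on $I$. ∎

**Lemma 11.** Assume (D1).

(i) If $u_1,u_2\in L^2(B)$ are nonzero $H^1_{\rm loc}$ solutions of $-\nabla\cdot A\nabla u=qu$ in $B$, with $q$ bounded, then $\langle u_1,w_ju_2\rangle\ne0$ for some $j$.

(ii) For a.e. $E\in I$, $\Gamma(E)^*$ is injective, and its range consists of solutions of $-\nabla\cdot A\nabla u=E\rho u$ in $B$.

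(iii) If $L_BP_{\rm sing}=0$, then $P_{\rm sing}=0$.

*Proof.* (i) Otherwise all moments of $\bar u_1u_2\in L^1(B)$ vanish, so $\bar u_1u_2=0$. The solutions lie in $H^2_{\rm loc}(B)$ and are therefore continuous. So $u_2$ vanishes on an open set, which contradicts unique continuation in $B$ [Hö, §17.2].

(ii), (iii) Represent all of $\mathcal H$ as $\int^\oplus\mathfrak h_E\,d\mu(E)$, where $\mu$ is Lebesgue measure plus a singular measure. By (3), the map $g\mapsto\rho^{-1/2}g$ is Hilbert–Schmidt from $\mathcal H$ to $H^1(O')$ for every $O'\Subset O$. Its kernels fit together to give maps $\Psi(E):\mathfrak h_E\to H^1_{\rm loc}(O)$ with
$$\rho^{-1/2}g=\int\Psi(E)\hat g(E)\,d\mu(E).$$
Test the identity $T\rho^{-1/2}g=\rho^{1/2}Hg$ against a countable dense family of test functions. This shows that for $\mu$-a.e. $E$ the range of $\Psi(E)$ consists of solutions in $O$.

The map $\Psi(E)$ is injective $\mu$-a.e. Otherwise a nonzero measurable section of its kernel would represent the zero function. By unique continuation, $a\mapsto(\Psi(E)a)|_B$ is also injective. This map is the kernel of $L_BP$, which proves both claims. ∎

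## 5. Proof of Theorem 2

We use the following consequence of Fubini's theorem and the Lebesgue density theorem.

**(R)** Let $Z\subset\Omega\times I$ be measurable, and fix one coordinate of $\xi$. For a.e. $(\omega,E)\in Z$ there is a sequence $0\ne t_l\to0$ such that adding $t_l$ to that coordinate gives again a point of $Z$. The same holds for measurable $Z\subset\Omega$.

By Theorem 1 the medium is good on a measurable set of full probability. By (R) and Lemma 9, almost surely (13) holds for every $w=w_j$ under (D1). Under (D2) it holds for every $w=1_{\{x\}}$ and every finite $B\ni x$.

We now prove two claims in each case.

* **Claim A.** Almost surely, $V(E)$ is a scalar for a.e. $E\in I$.
* **Claim B.** If $\kappa\ne0$, then almost surely $P_{\rm sing}=0$.

### 5.1 The photonic case

*Claim A.* The space $\mathfrak h_E$ is finite-dimensional and $\Gamma^*$ is injective, so $\Gamma$ is onto. Thus (13) says that $V(E)$ commutes with every $\Gamma w_j\Gamma^*$. If $a$ and $b$ were eigenvectors of $V(E)$ with different eigenvalues, then $\langle\Gamma^*a,w_j\Gamma^*b\rangle=0$ for all $j$. This contradicts Lemma 11(i) and (ii).

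*Claim B.* Write $M=M_+(E)$. By Theorem 1(c), $\mathfrak h_E\ne0$. So (12) and Lemma 11(ii) give $\operatorname{Im}M\ne0$ for a.e. $(\omega,E)$. We show that for a.e. $(\omega,E)$ the operator $M$ has no nonzero real eigenvalue.

First, suppose $Mu=\mu u$ with $\mu\in\mathbb R\setminus\{0\}$. Then $\langle u,(\operatorname{Im}M)u\rangle=0$. Since $\operatorname{Im}M\ge0$, we get $(\operatorname{Im}M)u=0$, and so $M^*u=\mu u$. The eigenspace therefore reduces $M$. As $M$ is compact, the Riesz projection $Q$ at $\mu$ is the orthogonal projection onto this eigenspace, and
$$MQ=M^*Q=\mu Q.\tag{14}$$

Suppose such eigenvalues occur on a set of positive measure. Then there is a closed disc $\mathbb D\subset\mathbb C\setminus\{0\}$, with rational centre and radius, for which the measurable set
$$Z=\{(\omega,E):\ \sigma(M)\cap\mathbb D\text{ is a single real point in the interior of }\mathbb D\}$$
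has positive measure. Fix a point of $Z$ at which $\operatorname{Im}M\ne0$ and (R) holds for every coordinate $\xi_{0,j}$. Let $\mu$ and $Q$ be the corresponding eigenvalue and projection. Let $R$ be the inverse of $\mu-M$ on $\operatorname{ran}(1-Q)$, extended by zero.

Fix $w=w_j$ and put $M_t=M(1-EtwM)^{-1}$. Let $Q_t$ be the Riesz projection of $M_t$ for $\mathbb D$, and let $\mu_t=\operatorname{Tr}(M_tQ_t)/\operatorname{Tr}Q_t$. These are analytic near $t=0$. By (R), (11) and (14), the identities
$$M_tQ_t=\mu_tQ_t,\qquad M_t^*Q_t=\mu_tQ_t$$
hold at $t=0$ and along a real sequence $t_l\to0$. So we may differentiate them at $t=0$.

Differentiate the first identity and apply $R$ on the left. Since $\dot M=EMwM$ and $RM=\mu R-(1-Q)$, we obtain
$$(1-Q)\dot Q=R\dot MQ=E\mu\big(\mu R-(1-Q)\big)wQ.$$
The second identity gives the same formula with $R^*$ in place of $R$. Subtracting,
$$(R-R^*)\,w_jQ=0\quad\text{for all }j.\tag{15}$$

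Now $R-R^*=R(M-M^*)R^*$ is nonzero, because $\operatorname{Im}M$ is nonzero and vanishes on $\operatorname{ran}Q$. Choose $\psi=(R-R^*)\phi\ne0$ and $u=Qu\ne0$. By (15), $\langle\psi,w_ju\rangle=0$ for all $j$.

Let $\mathcal D=-\nabla\cdot A\nabla-E\rho$. For every $y\in L^2(B)$, the functions $My$ and $M^*y$ lie in $H^1_{\rm loc}(B)$ and satisfy
$$\mathcal DMy=\mathcal DM^*y=y\quad\text{in }B.$$
Indeed, the corresponding equations hold at $E\pm i\varepsilon$, and (3) lets us pass to the limit. We have
$$\mu u=Mu,\qquad\mu\psi=MR\phi-M^*R^*\phi.$$
Hence $\mathcal Du=u/\mu$ and $\mathcal D\psi=\psi/\mu$. This contradicts Lemma 11(i).

So the hypothesis of Lemma 10 holds for a.e. $\omega$. Fix typical values of all coordinates other than $\xi_{0,0}$. By Lemmas 10 and 11(iii), $P_{\rm sing}=0$ for Lebesgue-a.e. value of $\xi_{0,0}$. Since $\xi_{0,0}$ has a density, Claim B follows by Fubini's theorem.

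### 5.2 The lattice case

Put $\gamma_x(E)=(P_{\rm ac}\delta_x)^\wedge(E)$ and $G_{xy}=\langle\delta_x,(H-E-i0)^{-1}\delta_y\rangle$. For a.e. $E\in I$, the vectors $\gamma_x$ span $\mathfrak h_E$ and $\operatorname{Im}G_{xx}=\pi\|\gamma_x\|^2$.

Let $x\ne y$ be neighbours, meaning that $H_{yx}\ne0$. The function $G_{yx}(z)$ is a linear combination of Herglotz functions, and $G_{yx}(z)\sim-H_{yx}z^{-2}$ at infinity. So it is a nonzero function of bounded type, and its boundary values are nonzero a.e.

*Claim B.* This step follows Jakšić and Last [JL]. Consider the set $Z$ of $(\omega,E)$ at which the boundary values exist and
$$\operatorname{Im}G_{xx}=0,\qquad\operatorname{Im}G_{yy}>0,\qquad G_{yx}\ne0.$$
At such a point, positivity of the matrix $\operatorname{Im}G$ gives $G_{xy}=\overline{G_{yx}}$. For $w=t1_{\{y\}}$ with $t\ne0$, (11) yields
$$\operatorname{Im}G^w_{xx}=\frac{t^2|G_{yx}|^2\operatorname{Im}G_{yy}}{|1-tG_{yy}|^2}>0.$$
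So any change of $\xi_y$ leaves $Z$. By (R), $Z$ is null.

Since the hopping graph is connected, for a.e. $(\omega,E)$ either $\mathfrak h_E=0$ or all $\gamma_x$ are nonzero. If $\kappa\ne0$, Theorem 1(c) forces the second alternative. Then $G_{xx}$ is non-real a.e. Lemma 10 with $B=\{x\}$ and Fubini's theorem give $P_{\rm sing}\delta_x=0$ almost surely, for every $x$.

*Claim A.* Letting $B$ increase in (13) gives $[V(E),\gamma_x\gamma_x^*]=0$. So almost surely, for a.e. $E$, every nonzero $\gamma_x$ is an eigenvector of $V(E)$.

Let $x,y$ be neighbours. By (R), almost surely there is $t\ne0$ such that $H^w$, with $w=t1_{\{y\}}$, is good and has the same property. Identify its spectral representation with that of $H$ through $W_+$. By Lemma 9 its velocity fibre is $V(E)$. By Lemma 8,
$$\gamma_x^w=\gamma_x+\frac{tG_{yx}}{1-tG_{yy}}\,\gamma_y.$$
If $\gamma_x$ and $\gamma_y$ had different eigenvalues, this vector would be nonzero and would not be an eigenvector. So neighbours have the same eigenvalue. By connectedness, $V(E)$ is a scalar.

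### 5.3 Conclusion

By Claim A and Theorem 1(b), $V(E)=v_\omega(E)\,\mathrm{Id}$, with $v_\omega(E)\ne0$ wherever $\mathfrak h_E\ne0$. Theorem 1(c) becomes
$$\operatorname{sgn}v_\omega(E)\cdot\dim\mathfrak h_E=\kappa.$$
Thus $\dim\mathfrak h_E=|\kappa|$ for a.e. $E\in I$. If $\kappa=0$, then $\mathcal H_{\rm ac}=0$, and $V=0$ by Theorem 1(b).

Let $\kappa\ne0$. Claim B gives Theorem 2(a), and $V=v_\omega(H)$. The density $d_0$ is positive a.e., by Lemma 11(ii) in the photonic case and because $\gamma_x\ne0$ on the lattice. So $v_\omega(E)$ is the density of $S\mapsto\operatorname{Tr}\chi_0V1_S(H)\chi_0$ divided by $d_0$. In particular it is jointly measurable.

Covariance gives $v_{\theta\omega}=v_\omega$ a.e. By ergodicity, $v_\omega=v$ is non-random. Finally, (9) reads
$$\int_Sv(E)\,n(E)\,dE=\frac{\kappa|S|}{2\pi}\quad\text{for all Borel }S\subset I.$$
This proves (2) and completes the proof of Theorem 2. ∎

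## 6. Proof of Proposition 4

Write the quasimomentum as $(\pi,\pi)+k$. Realize the Bloch operators on antiperiodic functions, with $\nabla$ replaced by $\nabla+ik$. Their forms have a fixed domain and depend analytically on $(k,\delta)$.

The antiunitary involution $\Theta u(x)=\overline{u(-x)}$ carries the operator at $(k,\delta)$ to the operator at $(k,-\delta)$. Choose an orthonormal basis of the double eigenspace consisting of $\Theta$-fixed vectors. Project it onto the two-band subspace at $(k,\delta)$, and orthonormalize it using the inverse square root of the Gram matrix. In this frame $H-\lambda_*$ is a real-analytic Hermitian matrix
$$h=h_0+h_1\sigma_1+h_2\sigma_2+h_3\sigma_3,\qquad h(0,0)=0,\qquad h(k,-\delta)=\overline{h(k,\delta)}.$$
So $h_0,h_1,h_3$ are even in $\delta$, and $h_2=\delta\big(t_*+O(|k|+|\delta|)\big)$. By hypothesis 3, $t_*\ne0$.

*The gap.* By hypothesis 1, $\det h(k,0)\le0$. Hence for small $(k,\delta)$ with $\delta\ne0$,
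$$\det h(k,\delta)=\det h(k,0)-\delta^2\big(t_*^2+O(|k|+|\delta|)\big)<0.$$
So $\lambda_*$ separates the two bands near $(\pi,\pi)$. Elsewhere it separates them by continuity and compactness. This gives the full gap. Complex conjugation gives $C(-\delta)=-C(\delta)$.

*The Chern number.* The bundle of the lowest $p$ bands is defined on $\mathbb T^2\times[-\delta_0,\delta_0]$ except at $(k,\delta)=(0,0)$. By Stokes' theorem, $C(\delta)-C(-\delta)$ equals, up to sign, its Chern number on a small sphere about that point. The lowest $p-1$ bands extend over the ball and contribute nothing. The remaining line bundle contributes, up to sign, the degree of the normalized vector $(h_1,h_2,h_3)$.

Since $h_2$ has the sign of $t_*\delta$, this map is homotopic to a suspension of its restriction to the equator $\delta=0$. So $2|C(\delta)|$ is the absolute value of the winding number of $\zeta(k)=(h_1+ih_3)(k,0)$ about $k=0$.

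The quarter turn commutes with $\Theta$. By hypothesis 2 it acts on the chosen basis by a real orthogonal matrix with square $-1$, that is, by $\pm i\sigma_2$. Therefore $\zeta$ changes sign when $k$ is rotated by a quarter turn. Its argument increases by the same odd multiple of $\pi$ on each quarter circle. The winding number is thus twice an odd number, and $C(\delta)$ is odd.

Finally, $\zeta$ is even in $k$ and $\lambda_{p+1}-\lambda_p=2|\zeta|$. If $|\zeta(k)|\ge c|k|^2$, then the winding number is that of the quadratic part of $\zeta$. On the unit circle this is a trigonometric polynomial of degree two without zeros, so it winds at most twice. Hence $|C(\delta)|=1$. ∎
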